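\documentclass{amsart}
\usepackage{amssymb}
\def\PP{{\mathbb P}} \def\AA{{\mathbb A}}
\def\O{{\mathcal O}} \def\E{{\mathcal E}} \def\Q{{\mathcal Q}}
\def\R{{\mathcal R}} \def\U{{\mathcal U}} \def\H{{\mathcal H}}
\def\GL{\operatorname{GL}} \def\Sym{\operatorname{Sym}} \def\Hom{\operatorname{Hom}}
\def\w{{\textstyle\bigwedge}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{df}[Conjecture]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Where the rows of Veronese Betti tables end}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13D02, 14F17}
\keywords{Syzygies, Veronese varieties, kernel bundles.}

\begin{abstract}
Ein and Lazarsfeld conjectured that row $q$ of the Betti table of the $d$-th Veronese embedding of $\PP^n$ ends at a position given by an explicit polynomial in $d$. We prove in characteristic zero that, for all $1\le q\le n-1$, this polynomial is correct up to an error $O((\log d)^{n-q-1})$. This confirms all of its terms except the constant term. For an arbitrary smooth projective variety we obtain a form of Park's asymptotic vanishing theorem that is optimal up to a power of $\log d$.
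\end{abstract}
\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic $0$. Let $V$ have dimension $n+1$, let $S=\Sym V$, and write $\PP^n=\operatorname{Proj}S$. The syzygies of the Veronese module $\bigoplus_i S_{id+b}$ over $\Sym(S_d)$ are given by the homology $K^d_{p,q}(V,b)$ of
$$\w^{p+1}S_d\otimes S_{(q-1)d+b}\to \w^{p}S_d\otimes S_{qd+b}\to \w^{p-1}S_d\otimes S_{(q+1)d+b}.$$
For fixed $q$ these groups form row $q$ of the Betti table. Let $b\ge0$, $0\le q\le n$ and $d\ge b+q+1$. Ein and Lazarsfeld \cite{EL1} (see \cite{EEL} and \cite[Theorem~2.1]{EL2} for this range of $d$) proved that $K^d_{p,q}(V,b)\ne0$ whenever
\begin{equation}\label{range}
\tbinom{d+q}{q}-\tbinom{d-b-1}{q}-q\ \le\ p\ \le\ \tbinom{d+n}{n}-\tbinom{d+n-q}{n-q}+\tbinom{n+b}{n-q}-q-1 .
\end{equation}

\begin{Conjecture}[Ein--Lazarsfeld]
$K^d_{p,q}(V,b)=0$ for $p$ outside the range \eqref{range}.
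\end{Conjecture}

The conjecture is known for the extreme rows $q=0$ and $q=n$ by arguments going back to Green \cite{G1} (see \cite[\S2]{EL2}), and it is known for $n=2$. The lower bound for $b=0$, $q=2$ is the conjecture of Ottaviani and Paoletti \cite{OP}, which Vu \cite{Vu} proved for $d=3$. For the upper bound in the rows $1\le q\le n-1$, Park \cite{P1,P2} showed that row $q$ ends at $\binom{d+n}{n}-\Theta(d^{n-q})$. For $q=1$, Kemeny \cite{K} proved a bound that agrees with \eqref{range} in the two highest orders. Our main theorem locates the ends of all these rows up to a power of $\log d$.

\begin{Theorem}\label{main}
Fix $n$, $b$ and $1\le q\le n-1$. There is a constant $C$ such that, for all $d\ge2$,
$$K^d_{p,q}(V,b)=0\quad\text{for}\quad p>\binom{d+n}{n}-\binom{d+n-q}{n-q}+C(\log d)^{n-q-1}.$$
\end{Theorem}

Together with \eqref{range}, this shows that for $b\geq 0$ row $q$ ends within $O((\log d)^{n-q-1})$ of the conjectured position. By \cite[Theorem~5.3]{KRW} there is an equivalent statement for the matching complex of $d$-subsets of a set with $(p+q)d+b$ elements: for $p$ as in the theorem, its rational homology $\tilde H_{p-1}$ contains no irreducible representation with at most $n+1$ rows. Theorem \ref{main} is a case of the following result.

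\begin{Theorem}\label{general}
Let $X$ be a smooth projective variety of dimension $n$, let $A$ be a very ample line bundle and let $B$ be any line bundle on $X$. There is a constant $C$ such that the following hold for all large $d$.
\begin{enumerate}
\item If $2\le q\le n+1$, then $K_{p,q}(X,B;A^d)=0$ for
$$p<\tbinom{d+q-1}{q-1}-C(\log d)^{q-2}.$$
\item If $1\le q\le n-1$, and $H^{q-1}(X,B)=0$ in case $q\ge2$, then $K_{p,q}(X,B;A^d)=0$ for
$$p>h^0(X,A^d)-\tbinom{d+n-q}{n-q}+C(\log d)^{n-q-1}.$$
\end{enumerate}
\end{Theorem}

Park's theorems give these statements with small multiples of $d^{q-1}$ and $d^{n-q}$ in place of the binomial coefficients. Our bounds are optimal apart from the logarithmic terms. For (2) this is \eqref{range}. For (1), the range \eqref{range} shows that $K^d_{p,q}(V,-q)=K^d_{p,q-1}(V,d-q)$ is nonzero for $p=\binom{d+q-1}{q-1}-q$.

We do not prove Conjecture 1 in full. The constant term of the upper bound is not determined here, and we do not obtain the lower bound in \eqref{range} for fixed $b\ge0$.

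The proofs concern the following bundles. Let $M_d$ be the kernel of the evaluation map $S_d\otimes\O\to\O(d)$ on $\PP^n$. Put $E^N_d=\w^{N-1}M_d\otimes\O(d)$ and $E^0_d=0$, so that there is an exact sequence
\begin{equation}\label{E}
0\to\w^NM_d\to\w^NS_d\otimes\O\to E^N_d\to0 .
\end{equation}
We must show that if a fixed twist of $E^N_d$ has nonzero $H^r$, then $N$ cannot be much less than $\binom{d+r}{r}$, the number of conditions that an $r$-plane imposes on forms of degree $d$. Our induction requires this for tensor products, with a bound that is independent of the number of factors.

\begin{df}
A \emph{system of degree $D$} is a product $\E=\bigotimes_{\alpha=1}^g E^{N_\alpha}_{d_\alpha}$, with its list of factors, where $g\ge1$, $N_\alpha\ge1$ and $D/2\le d_\alpha\le D$. We put $|\E|=\sum N_\alpha$, and we define the \emph{deficit} of $\E$ to be
$$\delta_r(\E)=\sum_{\alpha}\left(\binom{d_\alpha+r}{r}-N_\alpha\right).$$
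Let $\Phi_{n,r}(m,D)$ be the supremum of $0$ and of the deficits $\delta_r(\E)$ of the systems of degree $D$ on $\PP^n$ with $H^r(\E(m))\neq0$.
\end{df}

\begin{Theorem}\label{key}
For $1\le r\le n$ and $m\in\mathbb Z$ there is a constant $C$ such that $\Phi_{n,r}(m,D)\le C(\log D)^{r-1}$ for all integers $D\ge2$.
\end{Theorem}

A linear form $\ell$ splits $N$ forms of degree $d$ into $j$ forms on the hyperplane $\ell=0$ and $N-j$ forms of degree $d-1$. This mirrors Pascal's rule for $\binom{d+r}{r}$, and it is modelled on Green's proof of the theorems of Macaulay and Gotzmann \cite{G2}. There are two difficulties. First, a cohomology class might be concentrated on the hyperplane. We exclude this by a highest weight argument. Second, each of the $d$ steps might contribute an error. We therefore use the same hyperplane for a positive proportion of the steps, and show that the tensor product of the pieces removed carries a cohomology class on that hyperplane. An error then arises once for each batch of steps, and there are only $O(\log d)$ batches.

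Section \ref{prelim} gives the filtrations we use, a crude vanishing theorem, and the case of bounded degree. Section \ref{proof} carries out the induction and deduces the three theorems.

\section{Cohomology of kernel bundles}\label{prelim}

Fix $0\ne\ell\in V$. Let $L=k\ell$, let $P\subset G=\GL(V)$ be the stabilizer of $L$, and let $H\subset\PP^n$ be the hyperplane $\ell=0$. We write $\bar S_d$, $\bar M_d$, $\bar E^N_d$ for the objects attached to $\bar V=V/L$ and $H=\operatorname{Proj}\Sym\bar V$. The group $P$ acts on them through $\GL(\bar V)$. As $P$-equivariant bundles, $\O(H)=\O(1)\otimes L^{-1}$. All representations are rational and, except in Proposition \ref{bounded}, finite dimensional. We use two $P$-equivariant filtrations.

First, $M_d|_H$ has the subbundle $L\otimes S_{d-1}\otimes\O_H$, with quotient $\bar M_d$. Hence $\w^\nu M_d|_H$ and $E^N_d|_H$ have filtrations with quotients
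\begin{equation}\label{res}
L^s\otimes\w^sS_{d-1}\otimes\w^{\nu-s}\bar M_d\qquad\text{and}\qquad L^s\otimes\w^sS_{d-1}\otimes\bar E^{N-s}_d
\end{equation}
respectively. A choice of complement to $L$ in $V$ splits these filtrations as filtrations of vector bundles, so they remain exact on cohomology.

Second, for $d\ge2$, multiplication by $\ell$ gives an exact sequence of vector bundles
$$0\to L\otimes M_{d-1}\to M_d\to\mathcal G\to0,\qquad \mathcal G=\ker(\bar S_d\otimes\O_{\PP^n}\to\O_H(d)).$$
Let $F_j\subset E^N_d$ be the subbundle spanned by the products with at least $N-1-j$ factors from $L\otimes M_{d-1}$, for $0\le j\le N-1$. With $Q^j_d=\w^j\mathcal G\otimes\O(H)$ we have
\begin{equation}\label{F}
F_j/F_{j-1}=L^{N-j}\otimes E^{N-j}_{d-1}\otimes Q^j_d .
\end{equation}
Near a point of $H$, choose a frame $f_0,f_1,\dots$ of $\bar S_d\otimes\O$ such that $f_1,f_2,\dots$ restrict to a frame of $\bar M_d$. Then $\mathcal G$ has the frame $\ell f_0,f_1,f_2,\dots$. This gives exact sequences
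\begin{equation}\label{Q}
\begin{gathered}
0\to\w^j\bar S_d\otimes\O_{\PP^n}\to Q^j_d\to\w^j\bar M_d\otimes\O(H)\to0,\\
0\to\bar E^j_d\to Q^j_d|_H\to\w^j\bar M_d\otimes\O(H)\to0,
\end{gathered}
\end{equation}
and $\bar E^j_d$ is the image of $\w^j\bar S_d\otimes\O_H$ in $Q^j_d|_H$.

The next statement is the elementary part of the Borel--Weil--Bott theorem for the dual projective space.

\begin{Proposition}\label{weight}
Let $Y,Z$ be representations of $G$, and let $U$ be a representation of $\GL(\bar V)$ on which scalars act with weight $z$. If there is a nonzero $P$-map $L^w\otimes Y\otimes U\to Z$, then $w\ge z/n$.
\end{Proposition}
\begin{proof}
For some irreducible summand $U'$ of $U$ we get an injective $P$-map $L^w\otimes U'\to Z\otimes Y^*$. Let $\mu$ be the highest weight of $U'$. The image of a highest weight vector is an eigenvector for a Borel subgroup of $G$ contained in $P$, of weight $(w,\mu_1,\dots,\mu_n)$. This weight must be dominant, so $w\ge\mu_1\ge z/n$.
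\end{proof}

Call a bundle $\bigotimes_\beta\w^{\nu_\beta}M_{t_\beta}\otimes\O(u)$ \emph{elementary}, of \emph{size} $\sum\nu_\beta$, \emph{twist} $u$ and \emph{degrees} $t_\beta$. We use the same terms on $H$. Scalars act on its cohomology with weight $u+\sum\nu_\beta t_\beta$. The bundle $M_t$ is $1$-regular. In characteristic $0$, regularity is subadditive for tensor and exterior products of vector bundles \cite[\S1.8]{La}. Hence an elementary bundle of size $\nu$ and twist $u$ is $(\nu-u)$-regular.

\begin{Proposition}\label{crude}
Let $\H$ be an elementary bundle on $\PP^n$ of size $\nu$ and twist $u$, with all degrees at least $t>0$. If $r\ge1$ and $H^r(\H)\ne0$, then
$$\nu\ge(u+r+1)(t/n)^{r-1}.$$
\end{Proposition}
\begin{proof}
For $r=1$ this follows from regularity. Let $2\le r\le n$. We may assume that $u+r+1\ge1$ and, after increasing $u$, that $H^r(\H(1))=0$. Then the connecting map
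$$L^{-1}\otimes H^{r-1}(H,\H(1)|_H)\to H^r(\H)$$
is a surjective $P$-map. By \eqref{res} there is a nonzero $P$-map
$$L^{s-1}\otimes Y\otimes H^{r-1}(H,\bar\H)\to H^r(\H),$$
where $Y$ is a representation of $G$ and $\bar\H$ is elementary of size $\nu-s$ and twist $u+1$, with degrees at least $t$. Proposition \ref{weight} gives $n(s-1)\ge(\nu-s)t+u+1$. Since $u+1\ge-n$, we get $\nu\ge s\ge(\nu-s)t/n$. By induction, $\nu-s\ge(u+r+1)(t/n)^{r-2}$, and the claim follows.
\end{proof}

From now on $m_0=(3n)^n$. We often use the inequality $\binom{d+r}{r}\le(2d)^r$.

\begin{Corollary}\label{cor}
Let $r\ge1$. The following hold on $\PP^n$ and on $H$.
\begin{enumerate}
\item If $m\ge m_0$ and $N\le(3d)^r$, then $H^r(E^N_d(m))=0$.
\item Fix $m$ and $a$, and let $D$ be large in terms of $n,r,m,a$. Let $\H$ be an elementary bundle with degrees at least $D/2$. If for some $g\ge1$ its size is at most $agD^r$ and its twist is at least $m+gD/2$, then $H^{r+1}(\H)=0$.
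\end{enumerate}
\end{Corollary}
\begin{proof}
In (1) we may assume $r\le n$. If the group is nonzero, then $H^{r+1}(\w^NM_d(m))\ne0$ by \eqref{E}. Hence $N>m_0(d/n)^r\ge(3d)^r$. In (2), nonvanishing would give $agD^r\ge(m+gD/2)(D/2n)^r$. This fails for large $D$, uniformly in $g\geq 1$.
\end{proof}

Call a sheaf on $\PP^n$ \emph{light} if it has a finite filtration whose quotients are direct sums of bundles as in (2), on $\PP^n$ or on $H$. A light sheaf has $H^{r+1}=0$. This allows us to delete factors from a system.

\begin{Proposition}\label{delete}
Fix $1\le r\le n$, $m$ and $a$, and let $D$ be large in terms of these. Let $\E$ be a system of degree $D$ with $g$ factors, such that $|\E|\le agD^r$ and $H^r(\E(m))\ne0$. If $\E'$ is a system formed by some of these factors and $\delta_r(\E')\ge0$, then $H^r(\E'(m))\ne0$.
\end{Proposition}
\begin{proof}
We may assume $a\ge2^r$. Delete the factors outside $\E'$ one at a time, in decreasing order of $N_\alpha$. We claim that the average of the remaining $N_\alpha$ stays at most $aD^r$. This is clear while the deleted factors have $N_\alpha\ge aD^r$. After that, all remaining factors outside $\E'$ have $N_\alpha<aD^r$, and the average over $\E'$ is at most $(2D)^r$.

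Suppose that we delete $E^N_d$ from $E^N_d\otimes\R$. The bundle $\w^NM_d\otimes\R(m)$ is light, with $2a$ in place of $a$. By \eqref{E}, the map $\w^NS_d\otimes H^r(\R(m))\to H^r(E^N_d\otimes\R(m))$ is surjective. Hence $H^r(\R(m))\ne0$.
\end{proof}

We treat bounded degrees with the Kempf--Weyman construction \cite[Chapter~5]{W}. The point is that the number of factors is not bounded.

\begin{Proposition}\label{bounded}
For all $1\le r\le n$, $m$ and $D\geq 2$, the number $\Phi_{n,r}(m,D)$ is finite.
\end{Proposition}
\begin{proof}
Let $t$ run over the integers in $[D/2,D]$, and put $p_t=\dim S_t-\binom{t+r}{r}$. We have $E^N_t\cong\w^{e}M_t^*$ with $e=\dim S_t-N$, and the deficit of this factor is $e-p_t$. A system $\E$ is therefore a direct sum of products of Schur functors $\bigotimes_tS_{\mu^t}M_t^*$. By Pieri's rule, the conjugate of $\mu^t$ dominates the partition formed by the exponents $e_\alpha$ with $d_\alpha=t$. The function $x\mapsto\max(x-p_t,0)$ is convex, so every summand satisfies
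\begin{equation}\label{tail}
\delta_r(\E)\le\sum_t\sum_{i>p_t}\mu^t_i .
\end{equation}
It suffices to bound the right side for all $(\mu^t)$ such that $H^r(\bigotimes_tS_{\mu^t}M_t^*(m))\ne0$.

Let $U_t$ be a vector space of dimension $\dim S_t$, and let $\AA=\prod_t\Hom(U_t,S_t)$. Let $\mathcal Y\subset\PP^n\times\AA$ be the total space of $\bigoplus_t\Hom(U_t,M_t)$. By the Cauchy formula,
$$\mathcal M:=H^r(\mathcal Y,\O(m))=\bigoplus_{(\mu^t)}H^r\Big(\bigotimes_tS_{\mu^t}M_t^*(m)\Big)\otimes\bigotimes_tS_{\mu^t}U_t .$$
The map $\mathcal Y\to\AA$ is projective. Thus $\mathcal M$ is a finitely generated $k[\AA]$-module, equivariant for $\prod\GL(U_t)$, and it is supported where the fiber has dimension at least $r$. The fiber over $(f_t)$ is the common zero locus of the forms in the images of the $f_t$. A variety of dimension at least $r$ maps onto $\PP^r$ by a linear projection, so it imposes at least $\binom{t+r}{r}$ conditions on forms of degree $t$. Hence $\operatorname{rank}f_t\le p_t$ for all $t$ on the support of $\mathcal M$.

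Let $J$ be the ideal generated by the $(p_t+1)$-minors of all the $f_t$. A power of $J$ kills $\mathcal M$. Each of the finitely many modules $J^i\mathcal M/J^{i+1}\mathcal M$ is a quotient of $W_i\otimes k[\AA]/J$, for some finite dimensional polynomial representation $W_i$. The ring $k[\AA]/J$ involves only the $S_{\nu}U_t$ in which $\nu$ has at most $p_t$ rows \cite[\S6.1]{W}. Tensoring with $W_i$ adds a bounded number of boxes. This bounds the right side of \eqref{tail}.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We first show that a cohomology class can come from $F_j$ only if about $j$ forms already carry cohomology on $H$.

\begin{Proposition}\label{layer}
Let $2\le r\le n$, $m<m_0$, $d\ge2$ and $N\le(3(d-1))^r$. Suppose that $H^r(F_j(m))\to H^r(E^N_d(m))$ is nonzero. Then $H^{r-1}(H,\bar E^{j'}_d(m'))\ne0$ for some $m'>m$ and some $j'\le j+m_0-m$.
\end{Proposition}
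\begin{proof}
Choose a splitting $S_d=\ell S_{d-1}\oplus\bar S_d$, and let $\hat M$ be the kernel of the evaluation map
$$(\ell S_{d-1}\otimes\O(H))\oplus(\bar S_d\otimes\O)\to\O(d).$$
Then $M_d\subset\hat M\subset M_d(H)$. The sections of $\hat M$ are those whose polar part lies in the subbundle $\ell S_{d-1}\otimes\O_H$ of $M_d|_H$. There is an exact sequence
$$0\to M_{d-1}(1)\to\hat M\to\bar S_d\otimes\O\to0 .$$
Write $E=E^N_d$, $\hat E=\w^{N-1}\hat M\otimes\O(d)$ and $s=N-j$. Let $\hat F\subset\hat E$ be spanned by the products with at least $s-1$ factors from $M_{d-1}(1)$. It has a filtration with quotients $E^{s'}_{d-1}(s')\otimes\w^{N-s'}\bar S_d$ for $s\le s'\le N$.

Put $c=s-(m_0-m)$. Corollary \ref{cor}(1) gives $H^r(\hat F(-cH)(m))=0$. Since $c\le s-1$, we have $F_j\subset\hat F(-cH)$. Let $E'=E+\hat E(-cH)$, the sum being taken inside the rational sections of $E$. Then the map $H^r(F_j(m))\to H^r(E'(m))$ is zero. By the hypothesis, $H^r(E(m))\to H^r(E'(m))$ is not injective, so $H^{r-1}((E'/E)(m))\ne0$.

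Filter $E'/E$ by the order $i\ge1$ of the pole along $H$. Take a local frame of $M_d$ adapted to the subbundle $\ell S_{d-1}\otimes\O_H$. It shows that the $i$-th quotient is the subbundle of $E(iH)|_H$ spanned by the products with at least $c+i$ factors from $\ell S_{d-1}$. By \eqref{res}, this is a direct sum of bundles $\bar E^{j'}_d(i)$ with $j'\le N-c-i\le j+m_0-m$.
\end{proof}

We now set up the inductive step. Fix $2\le r\le n$ and $m<m_0$. Let $D$ be large in terms of $n,r,m$, and put
$$h=\Big\lfloor\frac{D}{8(4n)^r}\Big\rfloor,\qquad\Psi=\max_{m<m'\le m_0}\Phi_{n-1,r-1}(m',D).$$
Light sheaves are taken with $a=2^{r+1}$. We need two observations.

\smallskip
\noindent(A) Let $\E$ be a system of degree $D$ with $g$ factors. Let $\Q=\bigotimes_\gamma Q^{j_\gamma}_{t_\gamma}$ with all $t_\gamma\ge D/2$, and let $T=\bigotimes_\gamma\w^{j_\gamma}\bar S_{t_\gamma}$. Then $\E\otimes\Q(m)$ has a $P$-equivariant filtration whose first step is $\E(m)\otimes T$ and whose other quotients have the form
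$$L^w\otimes Y\otimes\H,\qquad w\le|\E|.$$
Here $Y$ is a representation of $G$, and $\H$ is an elementary bundle on $H$ with degrees at least $D/2$, size at most $|\E|+\sum j_\gamma$ and twist at least $m+gD/2$.

To see this, enlarge the factors of $T\otimes\O$ to those of $\Q$ one at a time. By \eqref{Q}, each new quotient is a vector bundle on $H$. Filter its factors by \eqref{res}, by \eqref{Q}, and by \eqref{E} on $H$. In particular, $\E\otimes\Q(m)$ is light if $|\E|+\sum j_\gamma\le2g(2D)^r$. The same argument applies with an extra factor $\w^\nu M_t$, $t\ge D/2$, provided that $\nu$ is added to the left side of this inequality.

\smallskip
\noindent(B) Let $\mathcal C$ have a $P$-equivariant filtration $(\mathcal C_y)$ with light quotients, and let $\sigma$ be a nonzero $P$-map defined on $H^r(\mathcal C)$. Take the first $y$ such that $\sigma$ is nonzero on the image of $H^r(\mathcal C_y)$. Since $H^{r+1}(\mathcal C_{y-1})=0$, the map $\sigma$ induces a nonzero $P$-map on all of $H^r(\mathcal C_y/\mathcal C_{y-1})$.

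\smallskip
Let $\E_0$ be a system of degree $D$ with $g$ factors, each of nonnegative deficit. Suppose that $Z=H^r(\E_0(m))$ is nonzero. We construct systems $\E_0,\dots,\E_I$ of degree $D$, integers $t_i,j_i,w_i$, and nonzero $P$-maps
$$\sigma_i:L^{w_i}\otimes H^r(\E_i\otimes\Q_i(m))\to Z,\qquad\Q_i=\bigotimes_{\gamma\le i}Q^{j_\gamma}_{t_\gamma}.$$
Start with $w_0=0$ and $\sigma_0=\mathrm{id}$. Suppose that $\E_{i-1}=E^N_t\otimes\R$ has a factor of degree $t>D-h$. Filter this factor by the $F_j$. By \eqref{F} and (A), the resulting quotients of $\E_{i-1}\otimes\Q_{i-1}(m)$ are light. So (B) gives an index $j_i$ and a map $\sigma_i$, with
$$t_i=t,\qquad\E_i=E^{N-j_i}_{t-1}\otimes\R,\qquad w_i=w_{i-1}+N-j_i .$$
We stop when all degrees are at most $D-h$. Then $\E_I$ is also a system of degree $D-h$.

Throughout the construction, $|\E_i|+\sum_{\gamma\le i}j_\gamma=|\E_0|\le g(2D)^r$, and every factor has $N\le(2D)^r$. Each factor is lowered at most $h$ times. Hence
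\begin{equation}\label{w}
w_i\le hg(2D)^r\qquad\text{and}\qquad w_i\le i(2D)^r .
\end{equation}
By Pascal's rule,
\begin{equation}\label{pascal}
\delta_r(\E_0)=\delta_r(\E_i)+\sum_{\gamma\le i}\epsilon_\gamma,\qquad\text{where }\ \epsilon_\gamma=\binom{t_\gamma+r-1}{r-1}-j_\gamma .
\end{equation}
Put $T_i=\bigotimes_{\gamma\le i}\w^{j_\gamma}\bar S_{t_\gamma}$. Let $\sigma_i^0:L^{w_i}\otimes H^r(\E_i(m))\otimes T_i\to Z$ be the pullback of $\sigma_i$ along $T_i\otimes\O\subset\Q_i$. The next proposition says that $\sigma_i$ is not concentrated on $H$.

\begin{Proposition}\label{descent}
For $0\le i\le I$ we have $\sigma^0_i\ne0$. In particular $H^r(\E_i(m))\ne0$.
\end{Proposition}
\begin{proof}
Otherwise (A) and (B) give a nonzero $P$-map $L^w\otimes Y\otimes H^r(H,\H)\to Z$, with $\H$ as in (A). By \eqref{w},
$$w\le w_i+|\E_i|\le(h+1)g(2D)^r.$$
Since $D$ is large, $\H$ has twist at least $gD/4$. By Proposition \ref{crude}, its size $\nu$ is at least $(gD/4)(D/2n)^{r-1}$. Proposition \ref{weight} now gives
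$$w\ge\frac{\nu D}{2n}\ge\frac{gD}{4}\Big(\frac{D}{2n}\Big)^r .$$
Thus $h+1\ge D/(4(4n)^r)$. For large $D$ this contradicts the choice of $h$.
\end{proof}

We bound the numbers $\epsilon_\gamma$ first one at a time, and then all together.

\begin{Proposition}\label{one}
For $1\le i\le I$ we have $\epsilon_i\le\Psi+m_0-m$.
\end{Proposition}
\begin{proof}
Write $\E_{i-1}=E^N_t\otimes\R$ as in the construction, and put $j=j_i$. The sheaf $F_{j-1}\otimes\R(m)$ is light, so $H^r(F_j\otimes\R(m))$ maps onto $H^r((F_j/F_{j-1})\otimes\R(m))$. Since $\sigma_i^0\ne0$, the map $\sigma^0_{i-1}$ is nonzero on the image of $H^r(F_j\otimes\R(m))\otimes T_{i-1}$. In particular
$$H^r(F_j\otimes\R(m))\to H^r(E^N_t\otimes\R(m))$$
is nonzero.

Using \eqref{E}, replace the factors of $\R$ one at a time by the trivial bundles that surject onto them. By \eqref{F} and (A), the kernel at each step is light after tensoring with $F_j(m)$. So $H^r(F_j\otimes\R(m))$ is a quotient of a direct sum of copies of $H^r(F_j(m))$, compatibly with the inclusion $F_j\subset E^N_t$. Therefore $H^r(F_j(m))\to H^r(E^N_t(m))$ is nonzero.

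We have $N\le(2D)^r\le(3(t-1))^r$, so Proposition \ref{layer} applies. It gives $m'>m$ and $j'\le j+m_0-m$ with $H^{r-1}(H,\bar E^{j'}_t(m'))\ne0$. If $m'\le m_0$, then $\delta_{r-1}(\bar E^{j'}_t)\le\Psi$ by definition. If $m'>m_0$, this deficit is negative by Corollary \ref{cor}(1). In both cases the bound on $\epsilon_i$ follows.
\end{proof}

\begin{Proposition}\label{many}
If $0\le i\le I$ and $H^r(\E_i(m+1))=0$, then $\epsilon_1+\dots+\epsilon_i\le\Psi$.
\end{Proposition}
\begin{proof}
We may assume that the sum is positive, so that $i\geq 1$. Put $\U=\bigotimes_{\gamma\le i}\bar E^{j_\gamma}_{t_\gamma}$. By hypothesis, the connecting map
$$L^{-1}\otimes H^{r-1}(H,\E_i(m+1)|_H)\otimes T_i\to H^r(\E_i(m))\otimes T_i$$
is surjective. Its composite with $\sigma_i^0$ is therefore nonzero. By naturality of connecting maps, this composite factors through the cohomology of $\E_i\otimes\Q_i(m+1)|_H$. By \eqref{Q}, the map $T_i\otimes\O_H\to\Q_i|_H$ factors through $\U$. We obtain a nonzero $P$-map
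$$L^{w_i-1}\otimes H^{r-1}(H,\E_i|_H\otimes\U(m+1))\to Z .$$
In particular all $j_\gamma\ge1$. So $\U$ is a system of degree $D$ on $H$, and $\delta_{r-1}(\U)=\epsilon_1+\dots+\epsilon_i$.

Now filter the factors of $\E_i|_H$ by \eqref{res}. This gives a system $\bar\E$ of degree $D$ on $H$ with $g$ factors, a representation $Y$ of $G$, and a nonzero $P$-map
$$L^w\otimes Y\otimes H^{r-1}(H,\bar\E\otimes\U(m+1))\to Z .$$
By \eqref{w}, $w\le w_i+|\E_i|\le(i+g)(2D)^r$. Scalars act on the cohomology group with weight at least $|\bar\E\otimes\U|\,D/2+m+1$. So Proposition \ref{weight} gives
$$|\bar\E\otimes\U|\le a'(i+g)D^{r-1},\qquad a'=2^{r+1}n+2|m+1| .$$
The system $\bar\E\otimes\U$ has $i+g$ factors, and $\delta_{r-1}(\U)>0$. Proposition \ref{delete}, applied on $H$, gives $H^{r-1}(H,\U(m+1))\ne0$. Hence $\delta_{r-1}(\U)\le\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
We use induction on $r$. A system $\E$ is $(-\delta_1(\E))$-regular. So $H^1(\E(m))\ne0$ implies $\delta_1(\E)\le-m-2$, which settles $r=1$.

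Let $r\ge2$ and write $\Phi=\Phi_{n,r}$. By Proposition \ref{bounded} we need only consider large $D$. Let $\E$ be a system of degree $D$ with $H^r(\E(m))\ne0$ and $\delta_r(\E)>0$. The average of its $N_\alpha$ is at most $(2D)^r$, so Proposition \ref{delete} applies to it with $a=2^r$.

If $m\ge m_0$, we keep a single factor of positive deficit and contradict Corollary \ref{cor}(1). Thus $\Phi(m,D)=0$ for large $D$ in this case. We proceed by descending induction on $m$.

Let $m<m_0$, and let $\E_0$ consist of the factors of $\E$ of nonnegative deficit. Then $H^r(\E_0(m))\ne0$ and $\delta_r(\E)\le\delta_r(\E_0)$. Construct $\E_0,\dots,\E_I$ as above. There are two cases.

Suppose first that $H^r(\E_I(m+1))=0$. Then \eqref{pascal} and Propositions \ref{descent} and \ref{many} give
$$\delta_r(\E_0)\le\Phi(m,D-h)+\Psi .$$
Otherwise, let $i$ be the least index with $H^r(\E_i(m+1))\ne0$, so that $\delta_r(\E_i)\le\Phi(m+1,D)$. If $i\ge1$, Proposition \ref{many} bounds $\epsilon_1+\dots+\epsilon_{i-1}$, and Proposition \ref{one} bounds $\epsilon_i$. Combining the two cases,
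$$\Phi(m,D)\le\max\big\{\Phi(m,D-h)+\Psi,\ \ \Phi(m+1,D)+2\Psi+m_0-m\big\}$$
for all large $D$.

By the two induction hypotheses, $\Psi=O((\log D)^{r-2})$ and $\Phi(m+1,D)=O((\log D)^{r-1})$. Each use of the first alternative reduces $D$ by at least a fixed proportion. After $O(\log D)$ such steps we reach either the second alternative or a bounded value of $D$, where Proposition \ref{bounded} applies. Therefore $\Phi(m,D)=O((\log D)^{r-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $M$ be the kernel of $H^0(A^d)\otimes\O_X\to A^d$, and let $B'$ be a line bundle on $X$. We claim that for $r\ge1$ and large $d$,
\begin{equation}\label{X}
H^r(X,\w^{N-1}M\otimes A^d\otimes B')\ne0\ \Longrightarrow\ N\ge\tbinom{d+r}{r}-C(\log d)^{r-1}.
\end{equation}
The reduction to projective space follows the idea of Raicu \cite{R}. Embed $X$ in $\PP^{n'}$ by $A$. For large $d$, the restriction $M_d|_X$ is the direct sum of $M$ and a trivial bundle. So the group in \eqref{X} is a summand of $H^r(\PP^{n'},E^N_d\otimes B')$. Take a finite resolution of $B'$ by direct sums of line bundles on $\PP^{n'}$. If the group is nonzero, then $H^{r'}(E^N_d(m))\ne0$ for some $r\le r'\le n'$ and some $m$ in a finite set that is independent of $d$. Theorem \ref{key} gives $N\ge\binom{d+r'}{r'}-C(\log d)^{r'-1}$, which implies \eqref{X} for large $d$.

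For large $d$ we have $H^i(B\otimes A^{jd})=0$ for all $i,j>0$. The sequences
$$0\to\w^NM\to\w^NH^0(A^d)\otimes\O_X\to\w^{N-1}M\otimes A^d\to0$$
then give the usual isomorphism
$$K_{p,q}(X,B;A^d)\cong H^{q-1}(X,\w^{p+q-1}M\otimes A^d\otimes B)\qquad(q\ge2).$$
So part (1) follows from \eqref{X} with $r=q-1$ and $N=p+q$.

Under the hypotheses of part (2), the same sequences embed $K_{p,q}(X,B;A^d)$ in $H^q(X,\w^{p+q}M\otimes B)$. Since $\det M=A^{-d}$, the latter group is Serre dual to
$$H^{n-q}(X,\w^{N-1}M\otimes A^d\otimes\omega_X\otimes B^{-1}),\qquad N=h^0(A^d)-p-q .$$
So part (2) follows from \eqref{X} with $r=n-q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{general}(2) with $X=\PP^n$, $A=\O(1)$ and $B=\O(b)$. The hypothesis holds because line bundles on $\PP^n$ have no intermediate cohomology. Enlarge $C$ to cover the finitely many remaining values of $d$.
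\end{proof}

\end{document}
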